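\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[OT2,T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\F{{\mathbb F}} \def\P{{\mathbb P}}
\def\H{{\rm H}} \def\Ga{\Gamma} \def\Gal{{\rm Gal}} \def\Ker{{\rm Ker}}
\def\Sel{{\rm Sel}} \def\Kum{{\rm Kum}} \def\Tr{{\rm Tr}} \def\loc{{\rm loc}}
\def\val{{\rm val}} \def\discr{{\rm discr}} \def\rk{{\rm rk}\,} \def\inv{{\rm inv}}
\def\GL{{\rm GL}} \def\SL{{\rm SL}} \def\GSp{{\rm GSp}}
\def\sF{{\mathcal F}} \def\O{{\mathcal O}} \def\p{{\mathfrak p}} \def\q{{\mathfrak q}}

\title{Hasse principle for hyperk\"ahler varieties\\ of Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
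\noindent
Let $\ell$ be an odd prime. An $\ell$-covering of an abelian surface determines a twisted form of Beauville's hyperk\"ahler variety of dimension $2\ell-2$. We prove the Hasse principle, unconditionally, for infinite families of these varieties attached to products of elliptic curves over $\Q$. Assuming that Shafarevich--Tate groups are finite, we prove it over number fields for abelian surfaces with large Galois image and for coverings that are restricted at only one or two places. The proofs vary a Selmer group in a family of solvable extensions of degree $\ell$. In the unconditional case the rational points come from Heegner points.
\end{abstract}

\section{Introduction}

Skorobogatov conjectured that the Brauer--Manin obstruction decides whether a K3 surface over a number field has a rational point \cite{Sk}. The same question can be asked about hyperk\"ahler varieties, which are the analogues of K3 surfaces in higher dimension. In this paper we answer it for families of hyperk\"ahler varieties of unbounded dimension.

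Let $A$ be an abelian surface over a number field $k$ and let $\ell$ be an odd prime. An {\em $\ell$-covering} $Y$ is the twist of $A$ by a class $\alpha\in\H^1(k,A[\ell])$, where $A[\ell]$ acts by translations. We call it non-trivial if $\alpha\neq0$. The sum of $\ell$ points of $Y$ is a well defined point of $A$. Let $\Kum_{\ell-1}(Y)$ be the variety of subschemes of $Y$ of length $\ell$ with sum zero. It is a form of the hyperk\"ahler variety of dimension $2\ell-2$ constructed by Beauville \cite{Be}. For $\ell=2$ the same definition would give the Kummer surfaces studied by Harpaz and Skorobogatov \cite{HS}. We consider two situations:

(1) $k=\Q$ and $A$ is a product of elliptic curves, where we use no conjecture;

(2) $k$ is any number field and $A$ is a product or a Jacobian, where we assume that Shafarevich--Tate groups are finite.

\noindent Our result in the first situation is the following.

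\medskip

\noindent{\bf Theorem A} {\em Let $E_1,E_2$ be semistable elliptic curves over $\Q$ with minimal discriminants $\Delta_1,\Delta_2$. Let $\ell\geq5$ be a prime of good ordinary reduction for both curves which divides none of the non-zero integers $\val_p(\Delta_i)$. Suppose that the Galois image in $\GL(E_1[\ell])\times\GL(E_2[\ell])$ contains $\SL(E_1[\ell])\times\SL(E_2[\ell])$. Let $Y=C_1\times C_2$, where $C_i$ is a non-trivial $\ell$-covering of $E_i$. Suppose that every prime $p$ with $Y(\Q_p)=\emptyset$ satisfies $p\equiv-1\bmod\ell$ and $p\nmid\Delta_1\Delta_2$. If $\Kum_{\ell-1}(Y)$ has points in all completions of $\Q$, then its $\Q$-points are Zariski dense.}

\medskip

For two non-isogenous semistable curves the conditions on $\ell$ hold for a set of primes of density one, by \cite{Se72} and Faltings' isogeny theorem. For each such $\ell$ the theorem gives rational points on $\Kum_{\ell-1}(Y)$ for infinitely many $Y$ with $Y(\Q)=\emptyset$; see the remark at the end of the paper. It also applies to all non-zero Selmer classes. In particular, an element of $\Sha(E_1)[\ell]$ and an element of $\Sha(E_2)[\ell]$ are always split by a common field of degree $\ell$. Splitting them one at a time gives degree $\ell^2$.

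In the second situation almost all restrictions on $Y$ can be dropped. The fourfolds have an elementary description in the product case. A smooth plane cubic is a 3-covering of its Jacobian. For two such cubics, $\Kum_2(C_1\times C_2)$ is birational to the variety of pairs of lines $\Lambda_1,\Lambda_2\subset\P^2$ together with an isomorphism $C_1\cap\Lambda_1\simeq C_2\cap\Lambda_2$.

\medskip

\noindent{\bf Theorem B} {\em Let $C_1,C_2$ be smooth plane cubics over a number field $k$, given by forms $F_1,F_2$. Suppose that the Galois group of the nine flexes of each $C_i$ is the full affine group of $\F_3^2$. Let $w_1\neq w_2$ be primes not dividing $6$ such that each $F_i$ is integral at each $w_j$, with geometrically irreducible reduction, and $\val_{w_j}(\discr(F_i))=\delta_{ij}$. Assume that the Jacobians of $C_1$ and $C_2$ have finite Shafarevich--Tate groups over all finite solvable extensions of $k$. If $\Kum_2(C_1\times C_2)$ has points in all completions of $k$, then its $k$-points are Zariski dense.}

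\medskip

Local solubility is a real condition. For example, the curve $x^3+py^3+p^2z^3=0$ has no points over unramified extensions of $\Q_p$. A cubic that reduces to the norm form of $\F_{p^3}$ has none over totally ramified extensions. The fourfold attached to such a pair has no $\Q_p$-point.

\medskip

\noindent{\bf Theorem C} {\em Let $A$ be the Jacobian of $y^2=f(x)$, where $f$ is a monic irreducible quintic over a number field $k$. Let $w$ be an odd prime at which $f$ is integral and $\val_w(\discr(f))=1$. Let $\ell$ be an odd prime such that the Galois image in $\GL(A[\ell])$ is $\GSp_4(\F_\ell)$. If $k$ has more than one prime above $2$, suppose that $\ell\not\equiv1\bmod8$. Assume that $A$ has finite Shafarevich--Tate group over all finite solvable extensions of $k$. Let $Y$ be any non-trivial $\ell$-covering of $A$ with a $k_w$-point. If $\Kum_{\ell-1}(Y)$ has points in all completions of $k$, then its $k$-points are Zariski dense.}

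\medskip

Such an $f$ has Galois group $S_5$ \cite[\S2]{HS}. Hence the condition on the Galois image holds for all but finitely many $\ell$, by theorems of Zarhin \cite{Za} and Serre \cite{Se00}.

The earlier work concerns quotients of 2-coverings by an involution. Swinnerton-Dyer's method \cite{SD} was applied to them in \cite{SSD,HS,Ha,Mo25,MS,BM}, always assuming finiteness of Shafarevich--Tate groups. These quotients are hyperk\"ahler only in dimension 2. Colliot-Th\'el\`ene and Skorobogatov \cite{CS} recently observed that the results for products of elliptic curves over $\Q$ become unconditional by the converse theorems announced by OpenAI. Those theorems concern elliptic curves over $\Q$. They do not cover the abelian varieties of dimension $\ell-1$ that occur in Theorem A, and we do not use them. We know of no previous Hasse principle, even a conditional one, for the varieties $\Kum_{\ell-1}(Y)$ with $\ell>2$.

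Here is the idea of the proof. A point of $\Kum_{\ell-1}(Y)$ comes from a torsor for
$$N_L=\Ker[\Tr:{\rm R}_{L/k}A\to A],$$
where $L$ is an algebra of degree $\ell$. We take $L$ with Galois group inside $\F_\ell\rtimes\F_\ell^*$. This loses nothing locally, since every field extension of degree $\ell$ of a local field has this form. We fix the cyclic extension $K/k$ corresponding to the quotient $\F_\ell^*$ and add ramified primes to $L$ one at a time. The relevant Selmer group of $N_L$ over $K$ then varies inside the fixed group $\H^1(K,A[\ell])$. Unlike in the quadratic case, it has several eigenspaces for $\Gal(K/k)$, and all of them must be controlled. We use primes inert in $K$ to move a class from one eigenspace to the next until it can be cancelled against another class. For each factor of $A$ this leaves only the component of $\alpha$. In Theorems B and C the Cassels--Tate pairing then shows that the torsor is trivial. In Theorem A we show instead that this component is a non-zero Kolyvagin class, up to a scalar, and that it is the leading term of a Heegner point on $N_L$.

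We owe much to earlier authors. The overall plan is that of \cite{HS}, which builds on \cite{MR10}. The twists $N_L$ for cyclic $L$, their local conditions and the pairing of Proposition \ref{CT} come from Mazur and Rubin \cite{MR07}; see also \cite{MR18}. Theorem A rests on W.~Zhang's proof of Kolyvagin's conjecture \cite{Zh}. Proposition \ref{rigid} is a case of the rigidity of Kolyvagin systems \cite{MR04,Ho06}, which we prove by McCallum's exchange of primes \cite{Mc}. The view of Kolyvagin derivatives as leading terms is due to Darmon \cite{Da92}. \c{C}iperiani and Wiles \cite{CW} used Heegner points to find points on a curve of genus 1 over solvable fields, with no need to control the degree.

We do not obtain weak approximation, and we do not treat $\Kum_{n-1}(Y)$ for composite $n$. The congruence $p\equiv-1\bmod\ell$ in Theorem A is a limitation of the method: it makes $p$ inert in $K$.

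Section \ref{main} states two general theorems and deduces Theorems A, B and C. Section \ref{galois} constructs the extensions $L$. Sections \ref{local} and \ref{global} treat the local conditions and the Selmer group, and Section \ref{heegner} treats Heegner points. In Section \ref{fibr} we find a locally soluble twist of odd Selmer rank. The proofs are completed in Section \ref{proof}.

\section{Main results}\label{main}

Throughout, $\ell$ is an odd prime, $\Ga_k=\Gal(\bar k/k)$, and $\omega:\Ga_k\to\F_\ell^*$ is the cyclotomic character.

Let $k$ be a number field. Let $A=\prod_{i=1}^rA_i$, where each $A_i$ is an abelian variety of positive dimension with a polarisation of degree prime to $\ell$. Let $Y$ be the $\ell$-covering given by $\alpha=(\alpha_i)$, where each $\alpha_i\in\H^1(k,A_i[\ell])$ is {\em non-zero}. The sum map $A^\ell\to A$ is invariant under diagonal translation by $A[\ell]$, so it twists to a morphism $Y^\ell\to A$. Let $W$ be its fibre over $0$. We write $\Kum_{\ell-1}(Y)$ for any smooth projective variety birational to $W/S_\ell$. Neither local solubility nor Zariski density of rational points depends on this choice.

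Let $G=\Gal(k(A[\ell])/k)$. We always assume the first of the following conditions.

\smallskip

{\bf (a)} $G$ consists of all $(g_i)\in\prod_i\GSp(A_i[\ell])$ such that the $g_i$ have the same multiplier.

{\bf (b)} Either $\ell\not\equiv1\bmod8$, or $k$ has only one prime above 2.

{\bf (c)} Each $A_i$ is the Jacobian of $y^2=f_i(x)$, with $f_i$ monic of odd degree. There are distinct odd primes $w_1,\ldots,w_r$ such that, for all $i$ and $j$, the polynomial $f_i$ is integral at $w_j$, $\val_{w_j}(\discr(f_i))=\delta_{ij}$, and $Y(k_{w_j})\neq\emptyset$.

{\bf (c$'$)} There are distinct primes $w_1,\ldots,w_r$ whose norms are non-squares modulo $\ell$, such that at $w_j$ the variety $A_j$ is semistable of toric rank 1, the other $A_i$ have good reduction, and $\alpha$ restricts to zero.

\begin{theo}\label{t1}
Assume (a), (b), and one of (c), (c$'$). Assume that each $A_i$ has finite Shafarevich--Tate group over every finite solvable extension of $k$. If $\Kum_{\ell-1}(Y)$ has points in all completions of $k$, then its $k$-points are Zariski dense.
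\end{theo}

For $k=\Q$ consider two further conditions.

\smallskip

{\bf (d)} Each $A_i$ is a semistable elliptic curve with good ordinary reduction at $\ell\geq5$, and $A_i[\ell]$ is ramified at every prime of bad reduction of $A_i$.

{\bf (e)} If $Y(\Q_p)=\emptyset$, then $p\equiv-1\bmod\ell$ and $A$ has good reduction at $p$.

\begin{theo}\label{t2}
Let $k=\Q$ and assume (a), (d) and (e). If $\Kum_{\ell-1}(Y)$ has points in all completions of $\Q$, then its $\Q$-points are Zariski dense.
\end{theo}

\noindent{\bf Remarks} 1. In both theorems we find a point of $Y$ over a solvable field of degree $\ell$, whatever the dimension of $A$.

\noindent 2. Condition (b) avoids the special case of the Grunwald--Wang theorem. Conditions (c) and (c$'$) serve only to make Selmer ranks odd.

\medskip

\noindent{\em Proof of Theorem A.} Over $\Q$ the character $\omega$ is surjective, so (a) holds. By the theory of the Tate curve, $E_i[\ell]$ is ramified at a bad prime $p$ exactly when $\ell\nmid\val_p(\Delta_i)$. This gives (d), and Theorem \ref{t2} applies. $\Box$

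\medskip

\noindent{\em Proof of Theorem B.} The Jacobian $E_i$ of $C_i$ is $y^2=x^3-27c_4x-54c_6$, where $c_4,c_6$ are the classical invariants of $F_i$, see \cite{An}. The discriminant of this cubic polynomial is $2^83^{12}\discr(F_i)$. A geometrically irreducible plane cubic over a finite field has a smooth rational point, so $C_i(k_{w_j})\neq\emptyset$. Thus (c) holds.

The class $\alpha_i$ is that of the $E_i[3]$-torsor of flexes. The hypothesis on flexes shows that $\alpha_i\neq0$ and that $G$ maps onto each $\GL(E_i[3])$. The inertia group at $w_1$ acts on $E_1[3]$ through a non-trivial transvection and acts trivially on $E_2[3]$. The conjugates of this transvection generate $\SL(E_1[3])\times\{1\}$. The same holds with the indices exchanged. This gives (a), and Theorem \ref{t1} applies with $\ell=3$. $\Box$

\medskip

\noindent{\em Proof of Theorem C.} This is Theorem \ref{t1} for $r=1$ with condition (c). $\Box$

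\section{Galois theory of affine extensions}\label{galois}

Over any field $k$, a character $\psi:\Ga_k\to\F_\ell^*$ and a class $\chi\in\H^1(k,\F_\ell(\psi))$ give a homomorphism $\Ga_k\to\F_\ell\rtimes\F_\ell^*\subset S_\ell$, up to conjugation. Let $L(\psi,\chi)$ be the corresponding \'etale algebra of degree $\ell$. It has $k$ as a direct factor if $\chi=0$, and is a field otherwise.

Now let $k$ and $A$ be as in Section \ref{main}, and let $K$ be the fixed field of $\Ker(\psi)$. We call $\psi$ {\em admissible} if its image $U$ has even order and $K$ is linearly disjoint from $k(A[\ell])$. We then fix a generator $\varphi$ of $\Gal(K/k)$ and put $u=\psi(\varphi)$. Thus $u\neq1$, and $u$ is not a square in $U$. The action of $\varphi$ on $\H^1(K,A_i[\ell])$ is diagonalisable with eigenvalues in $U$. We identify its invariants with $\H^1(k,A_i[\ell])$.

\begin{lem}\label{GW}
Assume (b). Let $S$ be a finite set of places containing those above $2$. For $v\in S$ let $\psi_v:\Ga_{k_v}\to\F_\ell^*$ be a character, equal to $1$ or $\omega$ if $v|2$. Then there is a surjective admissible $\psi$ which restricts to $\psi_v$ for all $v\in S$.
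\end{lem}
{\em Proof.} Add to $S$ a new prime $v_0\nmid\ell$ of good reduction whose norm is $1$ modulo $\ell-1$. Let $\psi_{v_0}$ be totally ramified of order $\ell-1$. Any $\psi$ with this local component is surjective and admissible. By the Grunwald--Wang theorem \cite[Ch.~X]{AT}, there is no obstruction to the existence of $\psi$ unless $8$ divides $\ell-1$, and the obstruction depends only on the $\psi_v$ with $v|2$. If there is only one such $v$, the obstruction vanishes, because $\psi_v$ is the restriction of a global character. $\Box$

\medskip

The next lemma is a version for several modules of the results of \cite[\S3]{HS}.

\begin{lem}\label{cocycles}
Let $\Omega/k$ be a finite Galois extension with group $\Delta$. Let $M_1,\ldots,M_n$ be absolutely simple $\F_\ell[\Delta]$-modules with $\H^1(\Delta,M_t)=0$, any two of which are equal or non-isomorphic. Let $b_t:\Ga_k\to M_t$ be cocycles, and suppose that those with values in any one module have linearly independent classes. Then, given $m_t\in M_t$, each element of $\Delta$ has a lifting $\gamma\in\Ga_k$ with $b_t(\gamma)=m_t$ for all $t$.
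\end{lem}
{\em Proof.} The image of $(b_t):\Ga_\Omega\to\bigoplus M_t$ is a $\Delta$-submodule. If it were proper, it would be killed by a non-zero map to a simple module. This would give a linear relation among the restrictions to $\Omega$ of the classes with values in that module. But restriction is injective because $\H^1(\Delta,M_t)=0$. So the map is onto. Now use $b_t(x\gamma)=b_t(x)+b_t(\gamma)$ for $x\in\Ga_\Omega$. $\Box$

\medskip

Fix an admissible $\psi$. A prime $q\nmid\ell$ of $k$ is {\em auxiliary} if $A$ has good reduction at $q$, $K$ is unramified at $q$, and the Frobenius element in $G\times\Gal(K/k)$ is $((g_i),\varphi)$ with all $g_i$ of multiplier $u$. There is then a single prime $\q$ of $K$ above $q$. We say that $q$ is {\em silent} for $A_i$ if $g_i$ has no eigenvalue in $U$. We say that $q$ has {\em type} $\{a,b\}$ for $A_i$ if the eigenvalues of $g_i$ in $U$, counted with multiplicity, are $a$ and $b=u/a$. The properties of $u$ give
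\begin{equation}\label{disj}
\{a,a^{-1}\}\cap\{b,b^{-1}\}=\emptyset.
\end{equation}

\begin{prop}\label{aux}
Let $S$ be a finite set of places containing the Archimedean places, those above $\ell$, those of bad reduction and those ramified in $K$. Let $\xi_v\in\H^1(k_v,\F_\ell(\psi))$ be given for $v\in S$. Then there are an auxiliary prime $q\notin S$ and a class $\xi\in\H^1(k,\F_\ell(\psi))$ which restricts to $\xi_v$ for $v\in S$, is ramified at $q$, and is unramified outside $S\cup\{q\}$. One can also impose either one of the following conditions.

{\rm (i)} The prime $q$ is silent for all $A_i$.

{\rm (ii)} Fix $i$ and $a,b\in U$ with $ab=u$. Fix linearly independent eigenvectors $\beta_1,\ldots,\beta_n\in\H^1(K,A_i[\ell])$ with eigenvalues in $\{a,b\}$, and a subset $J\subset\{1,\ldots,n\}$. Then $q$ has type $\{a,b\}$ for $A_i$ and is silent for the other factors, all $\beta_t$ are unramified at $\q$, and $\loc_\q(\beta_t)\neq0$ exactly when $t\in J$.
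\end{prop}
{\em Proof.} Write each $A_j[\ell]$ as an orthogonal sum of planes. Let $g\in G$ act on each plane by a matrix of determinant $u$ with irreducible characteristic polynomial. In case (ii) use ${\rm diag}(a,b)$ instead on one plane of $A_i[\ell]$.

Put $D=\F_\ell(\psi)$ and $D^*={\rm Hom}(D,\mu_\ell)=\F_\ell(\omega\psi^{-1})$. Let $H\subset\H^1(k,D^*)$ be the finite group of classes unramified outside $S$. For $\eta\in H$ put $f(\eta)=\sum_{v\in S}\inv_v(\xi_v\cup\eta)\in\F_\ell$. For $x\in U$ let $M(x)$ be the twist of $A_i[\ell]$ by the character $\varphi\mapsto x^{-1}$ of $\Gal(K/k)$. Then $\H^1(k,M(x))$ is the $x$-eigenspace of $\H^1(K,A_i[\ell])$.

Let $\Delta=G\times\Gal(K/k)$. The modules $M(a)$, $M(b)$, $D^*$ are absolutely simple and pairwise non-isomorphic. Their groups $\H^1(\Delta,-)$ vanish, since a central element acts on each by a non-trivial scalar: take $(-1,1)$ for the first two and $(1,\varphi)$ for the third. Apply Lemma \ref{cocycles} to a basis of $H$ and, in case (ii), to the $\beta_t$. We get a lifting $\gamma$ of $(g,\varphi)$ with two properties. First, $\eta(\gamma)=f(\eta)$ for all $\eta\in H$; this makes sense because $\gamma$ acts trivially on $D^*$. Secondly, if $\beta_t$ has eigenvalue $x$, then $\beta_t(\gamma)$ is non-zero in the line $M(x)/(\gamma-1)$ exactly when $t\in J$. By Chebotarev's theorem there is a prime $q\notin S$ which is unramified, with Frobenius element $\gamma$, in a finite Galois extension through which all these data factor. It satisfies (i) or (ii).

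Over $k_q$ we have $D\simeq\mu_\ell$ and $D^*\simeq\F_\ell$, and $\mu_\ell\not\subset k_q$. So $\H^1(k_q,D)$ is a line whose non-zero elements are ramified, and all of the dual line $\H^1(k_q,D^*)$ is unramified. Choose $\xi_q\neq0$ such that $\inv_q(\xi_q\cup\eta)=-\eta({\rm Frob}_q)$ for all local classes $\eta$. A class in $\H^1(k,D^*)$ unramified outside $S\cup\{q\}$ lies in $H$, so it is orthogonal to $(\xi_v)_{v\in S\cup\{q\}}$. The Poitou--Tate sequence \cite[Thm.~I.4.10]{ADT} now provides $\xi$. $\Box$

\section{Kummer map over a local field}\label{local}

In this section $A$ is any abelian variety with a polarisation of degree prime to $\ell$ over a field $k$ of characteristic zero. Let $\delta:A(k)/\ell\to\H^1(k,A[\ell])$ be the Kummer map. For an \'etale algebra $L$ of degree $\ell$, the abelian variety $N_L=\Ker[\Tr:{\rm R}_{L/k}A\to A]$ is the twist of $A\otimes\Lambda$ by $L$, where $\Lambda\subset\Z^\ell$ is the lattice of vectors with sum zero. Let $\iota:A[\ell]\to N_L$ be the diagonal embedding, and define
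$$\sF(L)=\Ker[\iota_*:\H^1(k,A[\ell])\to\H^1(k,N_L)].$$
This is the image of the Kummer map for the isogeny $\nu:N_L\to N_L'=N_L/\iota(A[\ell])$.

The polarisation of $A$ and the standard form on $\Lambda$, which has discriminant $\ell$, give a polarisation $\lambda:N_L\to N_L^t$. The $\ell$-primary part of $\Ker(\lambda)$ is $\iota(A[\ell])$. So the Weil pairing of $\lambda$ induces a perfect alternating pairing $A[\ell]\times A[\ell]\to\mu_\ell$. It does not depend on $L$, because $S_\ell$ acts trivially on the diagonal. When $k$ is a local field, it gives a non-degenerate symmetric pairing on $\H^1(k,A[\ell])$. We call a subspace {\em Lagrangian} if it is its own orthogonal complement.

\begin{lem}\label{F}
{\rm (i)} We have $\sF(L)\cap\delta(A(k))=\delta(\Tr\,A(L))$.

{\rm (ii)} If $k$ is a direct factor of $L$, then $\sF(L)=\delta(A(k))$.

{\rm (iii)} If $k$ is a local field, then $\sF(L)$ is Lagrangian.

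{\rm (iv)} If $k$ is $p$-adic with $p\neq\ell$, $A$ has good reduction and $L$ is unramified, then $\sF(L)$ is the unramified subgroup.
\end{lem}
{\em Proof.} The Kummer sequence of $A$ maps to $0\to N_L\to{\rm R}_{L/k}A\to A\to0$, with the identity on the last term. Hence $\iota_*\delta$ is the connecting map of the latter sequence, which gives (i). In (ii) the trace is onto, so $\delta(A(k))\subset\sF(L)$. Moreover $A$ is a direct factor of ${\rm R}_{L/k}A$, so a class in $\sF(L)$ dies in $\H^1(k,A)$. By local Tate duality \cite[Cor.~I.3.4]{ADT}, the Kummer images for an isogeny and for its dual annihilate each other exactly. Applying this to $\lambda=\lambda^t$ gives (iii). In (iv), $\nu$ extends to an \'etale isogeny of abelian schemes, and the claim follows from Lang's theorem. $\Box$

\begin{lem}\label{trace}
Let $k$ be $p$-adic with $p\neq\ell$, and let $L/k$ be cyclic and totally ramified of degree $\ell$. Suppose that $A$ is semistable and that the toric part of its reduction is split of rank $t\leq1$. Then $\dim A(k)/\Tr\,A(L)=\dim A(L)[\ell]-t$. If $t=0$, then $\sF(L)\cap\delta(A(k))=0$.
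\end{lem}
{\em Proof.} Up to uniquely $\ell$-divisible groups, $A(k)$ and $A(L)$ equal their $\ell$-primary torsion subgroups $T_k\subset T_L$. These can be read on the special fibres of the N\'eron models. Base change to $L$ changes neither the residue field nor the identity component, and multiplies the order of the constant group of components by $\ell^t$. By Lang's theorem $[T_L:T_k]=\ell^t$. Hence a generator $\sigma$ of $\Gal(L/k)$ satisfies $(\sigma-1)^2=\ell(\sigma-1)=0$ on $T_L$. It follows that $\Tr=\ell+\binom{\ell}{2}(\sigma-1)=\ell$ on $T_L$. So $A(k)/\Tr\,A(L)=T_k/\ell T_L$, which has the stated dimension. For $t=0$ we get $\Tr\,A(L)=\ell A(k)$, and Lemma \ref{F} (i) gives the last claim. $\Box$

\section{Selmer group and Cassels--Tate pairing}\label{global}

We return to the setting of Section \ref{main} and fix an admissible $\psi$ and a factor $A_i$. Let $L=L(\psi,\chi)$, and let $N$ be the variety $N_L$ formed from $A_i$. Define
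$$\Sel(A_i,L)=\{\beta\in\H^1(K,A_i[\ell])\ |\ \loc_w(\beta)\in\sF(L\otimes_kK_w)\text{ for all places $w$ of $K$}\}.$$
This is the $\nu$-Selmer group of $N$ over $K$. It is finite and stable under $\varphi$. For $\chi=0$ it is the usual Selmer group $\Sel_\ell(A_i/K)$.

\begin{lem}\label{planes}
Let $q$ be an auxiliary prime and let $V=\H^1(K_\q,A_i[\ell])$. If $q$ is silent for $A_i$, then $V=0$. If $q$ has type $\{a,b\}$, then the following hold.

{\rm (i)} $V$ is the orthogonal sum of two hyperbolic planes $V_x\oplus V'_x$, for $x=a,b$. Here $V_x$ and $V'_x$ are isotropic lines on which $\varphi$ acts by $x$ and $x^{-1}$ respectively. The unramified subgroup is $V_{\rm nr}=V_a\oplus V_b$.

{\rm (ii)} Every $\varphi$-stable Lagrangian subspace is the sum of one of $V_a,V'_a$ and one of $V_b,V'_b$.

{\rm (iii)} The space $\sF(L\otimes_kK_\q)$ is $V_{\rm nr}$ if $\chi$ is unramified at $q$, and is $V'=V'_a\oplus V'_b$ otherwise.
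\end{lem}
{\em Proof.} The Frobenius element of $K_\q$ acts by $h=g_i^{|U|}$, and $\dim V=2\dim\Ker(h-1)$. This is $0$ in the silent case and $4$ otherwise. On the Lagrangian subspace $V_{\rm nr}=A_i[\ell]/(h-1)$ the element $\varphi$ acts as $g_i$, so with eigenvalues $a,b$. It preserves the pairing, so its eigenvalues on $V/V_{\rm nr}$ are $a^{-1},b^{-1}$. By (\ref{disj}), the eigenvalues $a^{\pm1}$ and $b^{\pm1}$ cut out two orthogonal hyperbolic planes, and every $\varphi$-stable subspace decomposes along them. A hyperbolic plane has exactly two isotropic lines. This proves (i) and (ii). Part (iii) follows from (ii) and Lemmas \ref{F} and \ref{trace}. $\Box$

\medskip

We shall use (ii) as follows. Suppose that we are given Lagrangian local conditions at all places of $K$ other than $\q$, almost all unramified and permuted by $\varphi$. By Poitou--Tate duality the global classes satisfying these conditions have Lagrangian image in $V$. We call it the {\em relaxed image} at $q$. It is $\varphi$-stable, so it has the form described in (ii).

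\begin{prop}\label{CT}
Suppose that $\Sel(A_i,L)=\F_\ell\,\alpha_i$ and that $\chi$ is ramified at some auxiliary prime. Suppose also that $N(K)$ is infinite or that $\Sha(A_i/LK)$ is finite. Then $\iota_*\alpha_i=0$ in $\H^1(k,N)$, and $N(k)$ is Zariski dense in $N$.
\end{prop}
{\em Proof.} A generator $\sigma$ of $\F_\ell\subset S_\ell$ defines an automorphism of $N_K$. It makes $N_K$ a module over $\Z[\zeta_\ell]$. The endomorphism $\pi=\sigma-\sigma^{-1}$ generates the prime above $\ell$, and its kernel is $\iota(A_i[\ell])$. Thus we have an exact sequence
$$0\to N(K)/\pi\to\Sel(A_i,L)\to\Sha(N/K)[\pi]\to0.$$
We claim that the last group is zero. If $N(K)$ is infinite, this holds because $N(K)/\pi\neq0$.

Suppose instead that $\Sha(A_i/LK)$ is finite. Since $N_K$ is an isogeny factor of ${\rm R}_{LK/K}A_i$, the group $T=\Sha(N/K)\{\ell\}$ is finite. It is a cyclic $\Z[\zeta_\ell]$-module, as $\dim T[\pi]\leq1$. Write $\lambda=\theta\pi$, where $\theta:N_K\to N_K^t$ is an isogeny of degree prime to $\ell$. From $\sigma^t\lambda\sigma=\lambda$ we get $\sigma^t\theta=\theta\sigma^{-1}$ and $\theta^t=-\theta$. As $U$ has even order, there is an involution $c\in\Gal(K/k)$ with $\psi(c)=-1$. It conjugates $\sigma$ to $\sigma^{-1}$ and fixes $\lambda$, so it conjugates $\theta$ to $-\theta$.

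The Cassels--Tate pairing is functorial and invariant under $c$. It satisfies $\langle x,fy\rangle=-\langle y,f^tx\rangle$ for every $f:N_K\to N_K^t$. Indeed, this is the antisymmetry theorem of \cite{Fl} and \cite{PS}, applied to the symmetric homomorphism on $N_K\times N_K$ with off-diagonal entries $f$ and $f^t$. Define a non-degenerate pairing on $T$ by $(x,y)=\langle x,\theta cy\rangle$. Then
$$(y,x)=\langle cx,\theta y\rangle=\langle x,c(\theta y)\rangle=-(x,y),\qquad
(\sigma x,y)=\langle x,\theta\sigma^{-1}cy\rangle=(x,\sigma y).$$
Let $x$ generate $T$ and let $s,t\in\Z[\zeta_\ell]$. Then $(sx,tx)=(tx,sx)=-(sx,tx)$. As $\ell$ is odd, the pairing is zero. So $T=0$, and the claim follows.

Thus $\iota_*\alpha_i$ vanishes over $K$. It vanishes over $k$ because $[K:k]$ is prime to $\ell$. Hence $N_L'(k)/\nu N(k)\neq0$, and so $N_L'(k)/\ell\neq0$. The composition factors of $N_L'[\ell]$ are twists of $A_i[\ell]$, so $N_L'(k)[\ell]=0$. Therefore $N_L'(k)$ and $N(k)$ are infinite.

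It remains to see that $N$ is simple over $k$. The ramification of $\chi$ shows that $LK$ is linearly disjoint from $k(A[\ell])$. So $\Ga_{LK}$ acts absolutely irreducibly on the rational Tate module $V_\ell(A_i)$. Every subrepresentation of $V_\ell(N)=V_\ell(A_i)\otimes\Lambda$ therefore comes from a subrepresentation of $\Lambda\otimes\Q_\ell$. But $\Lambda\otimes\Q_\ell\simeq\Q_\ell(\zeta_\ell)$ is irreducible under $\Gal(LK/K)$. $\Box$

\section{Heegner points}\label{heegner}

In this section $k=\Q$, conditions (a) and (d) hold, and $E=A_i$. Let $K$ be an imaginary quadratic field of discriminant less than $-4$ in which $\ell$ and all primes of bad reduction of $A$ split. Its character $\psi$ is admissible, because $K$ is ramified at a prime that is unramified in $\Q(A[\ell])$. Here $u=-1$ and $\varphi$ is complex conjugation. The auxiliary primes are the primes $q\equiv-1\bmod\ell$ that are inert in $K$. Let $a_q$ be the trace of Frobenius for $E$. If $\ell\nmid a_q$, then $q$ is silent for $E$. Otherwise $q$ has type $\{1,-1\}$ and is called a {\em Kolyvagin prime}.

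We recall Kolyvagin's construction from \cite{Gr}. Let $n$ be a product of distinct auxiliary primes and let $K[n]$ be the ring class field of conductor $n$. Then $\Gal(K[n]/K[1])$ is the product of the inertia groups $\langle\sigma_q\rangle$ for $q|n$, where $\sigma_q$ has order $q+1$. Moreover $E(K[n])[\ell]=0$. Put
$$\Tr_q=\sum_{j=0}^q\sigma_q^j,\qquad D_q=\sum_{j=0}^qj\sigma_q^j.$$
The Heegner points $y_n\in E(K[n])$ satisfy $\Tr_q\,y_n=a_qy_{n/q}$ \cite[Prop.~3.10]{Da04}. For a product $m$ of distinct Kolyvagin primes let
$$P_m=\sum_ss\prod_{q|m}D_q\,y_m,$$
where $s$ runs over liftings of the elements of $\Gal(K[1]/K)$. There is a unique class $\kappa_m\in\H^1(K,E[\ell])$ which restricts to $\delta(P_m)$ over $K[m]$.

Let $\Sel(m)\subset\H^1(K,E[\ell])$ be defined by the condition $V'$ at the primes dividing $m$ and by the Kummer image elsewhere. We use three known facts.

\smallskip

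(K1) The class $\kappa_m$ lies in $\Sel(m)$. It lies in an eigenspace of $\varphi$, whose sign changes when a prime is added to $m$ \cite[Props.~5.4, 6.2]{Gr}, \cite[Lemma 1.7.3]{Ho04}.

(K2) If $q\nmid m$ is a Kolyvagin prime, then $\loc_\q(\kappa_{mq})=0$ if and only if $\loc_\q(\kappa_m)=0$. This is \cite[Prop.~6.2]{Gr} combined with (K1).

(K3) There is an $m$ with $\kappa_m\neq0$. This is Zhang's theorem \cite[Thm.~1.1]{Zh}. It applies because $E$ is semistable, $\ell\geq5$ is good, ordinary and unramified in $K$, all bad primes split in $K$, and the representation on $E[\ell]$ is surjective and ramified at all bad primes.

\smallskip

\noindent The local condition at $q|m$ used in \cite{Ho04} is the kernel of restriction to a completion of $K[q]$. It is a $\varphi$-stable Lagrangian complement to $V_{\rm nr}$, so it equals $V'$ by Lemma \ref{planes}.

\begin{prop}\label{rigid}
If $\dim\Sel(m)=1$, then $\kappa_m\neq0$.
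\end{prop}
{\em Proof.} In this proof all indices are products of distinct Kolyvagin primes. Write $n*q$ for $nq$ if $q\nmid n$, and for $n/q$ if $q|n$. Suppose that $\kappa_n\neq0$. If $\loc_\q(\kappa_n)\neq0$, then $\kappa_{n*q}\neq0$ by (K2). In any case we have the following.

\smallskip

$(*)$ There are infinitely many Kolyvagin primes $q'$ such that $\loc_{\q'}(\kappa_n)\neq0$ and $\kappa_{(n*q)q'}\neq0$.

\smallskip

\noindent Indeed, the relaxed image at $q$ contains a line in each eigenspace. So there is a non-zero eigenvector $\beta$, of sign opposite to that of $\kappa_n$, which satisfies the conditions defining $\Sel(n)$ away from $q$. Proposition \ref{aux} (ii) gives infinitely many $q'\nmid nq$ at which $\kappa_n$ and $\beta$ are both non-zero. At $q'$ the classes $\beta$ and $\kappa_{nq'}$ span the two isotropic lines of the same hyperbolic plane, by (K1) and (K2). So their local pairing there is non-zero. Away from $q$ and $q'$ they lie in a common Lagrangian subspace. Global reciprocity forces $\loc_\q(\kappa_{nq'})\neq0$, and (K2) gives $(*)$.

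Starting from (K3), we can therefore insert the primes of $m$ one at a time and reach a multiple $n$ of $m$ with $\kappa_n\neq0$. Call such an $n$ minimal if it has the least possible number of prime factors. For minimal $n$ the class $\kappa_n$ vanishes at every prime dividing $n/m$, by (K2). Hence it spans $\Sel(m)$.

Suppose that $n$ is minimal and that $q$ divides $n/m$. Take $q'$ as in $(*)$. Then $n'=nq'/q$ is minimal too, so $\kappa_{n'}$ spans $\Sel(m)$ and vanishes at $q'$. But $\kappa_n\in\Sel(m)$ does not vanish at $q'$. This contradiction shows that $n=m$. $\Box$

\begin{prop}\label{point}
Let $L=L(\psi,\chi)$, where $\chi\neq0$ and $LK/K$ is ramified only above auxiliary primes. If $\dim\Sel(E,L)=1$, then $N(K)$ is infinite.
\end{prop}
{\em Proof.} Let $n$ be the product of the primes above which $LK/K$ ramifies. Write $n=mm'$, where $m$ is the product of the Kolyvagin primes among them. By Lemmas \ref{F} and \ref{planes}, the local conditions for $\Sel(E,L)$ and $\Sel(m)$ agree at all places of good reduction not above $\ell$. At the remaining finite places $LK/K$ is unramified, and the group of components has order prime to $\ell$ by (d). So the trace is onto there \cite[Props.~4.2, 4.3]{Ma}, and the conditions agree by Lemma \ref{F} (i), (iii). Thus $\Sel(E,L)=\Sel(m)$, and $\kappa_m\neq0$ by Proposition \ref{rigid}. Since $E(K[n])[\ell]=0$, restriction to $K[n]$ is injective on $\H^1(K,E[\ell])$. Therefore
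\begin{equation}\label{indiv}
P_m\notin\ell E(K[n]).
\end{equation}

Let $\O=\Z_\ell[\zeta_\ell]$, with maximal ideal $\p$. Let $\rho:\Ga_K\to\O^*$ be a character of order $\ell$ that cuts out $LK$. Complex conjugation inverts $\rho$, so $\rho$ is trivial on the id\`eles of $\Q$. Its conductor is $n$. Hence $LK\subset K[n]$, and $z_q=\rho(\sigma_q)-1$ generates $\p$ for every $q|n$. In the free $\O$-module $M=E(K[n])\otimes\O$ consider
$$y_\rho=\sum_{\gamma\in\Gal(K[n]/K)}\rho(\gamma)\,\gamma y_n=\sum_s\rho(s)\,s\prod_{q|n}e_q\,y_n,
\qquad e_q=\sum_{j=0}^q\rho(\sigma_q)^j\sigma_q^j.$$
We have $e_q=\Tr_q+z_qD'_q$, where $D'_q\equiv D_q\bmod\p$. If $q|m$, then $a_q\in\ell\O\subset\p^2$. Expand the product over $q|m$ and use $\Tr_q\,y_n=a_qy_{n/q}$. With $z=\prod_{q|m}z_q$, every term that contains some $\Tr_q$ lies in $z\p M$. Hence
$$\prod_{q|m}e_q\,y_n\equiv z\prod_{q|m}D_q\,y_n\mod z\p M.$$
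For $q|m'$ we use only that $e_q\equiv\Tr_q\bmod\p$. As $\rho(s)\equiv1\bmod\p$, we obtain
$$y_\rho\equiv z\Big(\prod_{q|m'}a_q\Big)P_m\mod z\p M.$$
The $a_q$ with $q|m'$ are units, and $M/\p M=E(K[n])/\ell$. So $y_\rho\neq0$ by (\ref{indiv}). Thus a non-trivial character of $\Gal(LK/K)$ occurs in $E(LK)\otimes\Q_\ell(\zeta_\ell)$. Consequently the kernel $N(K)$ of $\Tr:E(LK)\to E(K)$ has positive rank. $\Box$

\section{Generalised Kummer varieties}\label{fibr}

Let $W_L$ be the twist of $W$ by an \'etale algebra $L$ of degree $\ell$, for the action of $S_\ell$. It is a torsor with class $\iota_*\alpha$ for the variety $N_L$ formed from $A$. So it has a rational point exactly when $\alpha_i\in\sF(L)$ for all $i$. It maps onto $W/S_\ell$. Conversely, the action of $S_\ell$ on $W$ is generically free, and each rational point of the free part of the quotient lifts to some $W_L$.

Suppose that $\Kum_{\ell-1}(Y)$ has a $k_v$-point. Its $k_v$-points are then Zariski dense, so $\alpha\in\sF(L_v)$ for some algebra $L_v$ over $k_v$. If $L_v$ is not a field, then $Y$ has a point of degree prime to $\ell$ over $k_v$, and hence a $k_v$-point. Whenever $Y(k_v)\neq\emptyset$ we take $L_v=k_v^\ell$. If $L_v$ is a field, its Galois group is a solvable transitive subgroup of $S_\ell$. By Galois' theorem it is conjugate to a subgroup of $\F_\ell\rtimes\F_\ell^*$. In all cases we obtain local data with
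\begin{equation}\label{data}
\alpha\in\sF(L(\psi_v,\chi_v)).
\end{equation}
For a finite place $v\nmid\ell$ we have $\psi_v=\omega$ if $L_v$ is ramified, and $\psi_v=1$ otherwise.

Call a global pair $(\psi,\chi)$ {\em odd} if $\psi$ is admissible, $\chi$ is ramified at some auxiliary prime, and each $\Sel(A_i,L(\psi,\chi))$ contains $\alpha_i$ and has odd dimension. To compute parities we use \cite[Thm.~1.4]{MR07}. It says that the dimensions of the Selmer groups for two systems $(\sF_w)$, $(\sF'_w)$ of Lagrangian conditions differ by $\sum_w\dim\sF_w/(\sF_w\cap\sF'_w)$ modulo 2. By Lemma \ref{F} this gives
\begin{equation}\label{par}
\dim\Sel(A_i,L)\equiv\dim\Sel_\ell(A_i/K)+\sum_vd_i(v)\mod2,
\end{equation}
where $v$ runs over the places of $k$ and
$$d_i(v)=\sum_{w|v}\dim A_i(K_w)/\Tr\,A_i(L\otimes_kK_w).$$
For a given order of $\psi$, the number $d_i(v)$ depends only on the restrictions of $\psi$ and $\chi$ to $k_v$. It is zero if $\chi$ restricts to zero.

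\begin{prop}\label{start1}
Under the hypotheses of Theorem \ref{t1}, including local solubility, there is an odd pair.
\end{prop}
{\em Proof.} Let $S$ be a finite set containing the Archimedean places, those above $2\ell$, the $w_j$, the places of bad reduction and those where $\alpha$ is ramified. In case (c) include also the places where some $f_i$ is not integral or has non-unit discriminant. Choose local data (\ref{data}) for $v\in S$; those at the $w_j$ will be specified below. Lemma \ref{GW} gives a surjective admissible $\psi$. Put $\chi_v=0$ at the places outside $S$ that ramify in $K$. Proposition \ref{aux} (i) gives a class $\chi$ with all the prescribed components, ramified elsewhere at a single silent auxiliary prime. By Lemmas \ref{F} and \ref{planes} we have $\alpha_i\in\Sel(A_i,L)$, and $d_i(v)=0$ for $v\notin S$. It suffices to give two choices of data at each $w_j$ such that passing from one to the other changes (\ref{par}) for $i=j$ only.

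{\em Case (c$'$).} Let $v=w_j$. Take $\psi_v=\omega$, and let $\chi_v$ be either zero or non-zero. Both choices satisfy (\ref{data}), since $\alpha$ vanishes at $v$. We can use the same $\psi$ for both. So we must show that $d_i(v)\equiv\delta_{ij}\bmod2$ when $\chi_v\neq0$.

Let $t\in\F_\ell^*$ be the norm of $v$, and let $f$ be its order. As $t$ is not a square, $f$ is even and the number $(\ell-1)/f$ of places $w|v$ is odd. The field $K_w$ is unramified of degree $f$, so it splits the toric part of the reduction. The field $L_v$ is totally ramified, so $A_i[\ell]$ is unramified over it. Its Frobenius element $h$ acts with multiplier $t$. The space $A_i(L_vK_w)[\ell]$ is the sum of the spaces $\Ker(h-x)$ for $x\in\langle t\rangle$. Now $x\neq t/x$, and $\Ker(h-x)$ and $\Ker(h-t/x)$ have equal dimensions. So $\dim A_i(L_vK_w)[\ell]$ is even, and Lemma \ref{trace} gives the assertion.

{\em Case (c).} Take $\chi_{w_j}=0$, and let $\psi_{w_j}$ be either trivial or unramified and surjective. Both choices satisfy (\ref{data}), since $Y(k_{w_j})\neq\emptyset$. The sum of the $d_i(v)$ is the same for all choices. Let $F=k(\sqrt e)$ be the quadratic subfield of $K$. The two choices make $w_j$ split and inert in $F$ respectively. We have
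$$\dim\Sel_\ell(A_i/K)\equiv\rk A_i(K)\equiv\rk A_i(F)\equiv\dim\Sel_2(A_i/k)+\dim\Sel_2(A_i^F/k)\mod2,$$
where $A_i^F$ is the quadratic twist. For the middle congruence, note that the irreducible rational representations of $\Gal(K/k)$ that do not factor through $\Gal(F/k)$ have even dimension. For the outer ones, note that the curves have rational points. So the finite Shafarevich--Tate groups carry non-degenerate alternating pairings \cite{PS}. Also $A_i(K)[\ell]=0$ and $A_i[2]=A_i^F[2]$.

By the formula of Kramer \cite{Kr}, extended to principally polarised abelian varieties in \cite[Thm.~10.12]{Mo19}, the right hand side is congruent to $\sum_vh_v$. Here $h_v=\dim_{\F_2}A_i(k_v)/\Tr\,A_i(F\otimes_kk_v)$. Let $v\notin S$. If $v$ is unramified in $F$, then $h_v=0$. If it is ramified, then $h_v=\dim A_i(k_v)[2]$, see \cite[\S4]{HS}. This is one less than the number of irreducible factors of $f_i$ over $k_v$. Since $\deg f_i$ is odd, in both cases $(-1)^{h_v}$ is the Hilbert symbol $(\discr(f_i),e)_v$. The product formula gives
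$$(-1)^{\dim\Sel_\ell(A_i/K)}=\prod_{v\in S}(-1)^{h_v}(\discr(f_i),e)_v.$$
The factor at $v$ depends only on $\psi_v$. At $w_j$ the N\'eron model of $A_i$ has connected special fibre \cite[\S2]{HS}, so $h_{w_j}=0$ by \cite[Props.~4.2, 4.3]{Ma}. The symbol at $w_j$ is $-1$ exactly when $i=j$ and $w_j$ is inert in $F$. $\Box$

\begin{prop}\label{start2}
Under the hypotheses of Theorem \ref{t2}, including local solubility, there is an odd pair such that $K$ is as in Section \ref{heegner} and $LK/K$ is ramified only above auxiliary primes.
\end{prop}
{\em Proof.} Let $R$ be the finite set of primes $p$ with $Y(\Q_p)=\emptyset$. Choose $K$ as in Section \ref{heegner} with all primes of $R$ inert. They are auxiliary by (e). For $p\in R$ the algebra $L_p$ in (\ref{data}) is ramified, by Lemma \ref{F} (iv). So $\psi_p=\omega$, which is the restriction of $\psi$ because $p\equiv-1\bmod\ell$.

Let $S$ consist of $R$, $\infty$, $\ell$, the bad primes and the primes ramified in $K$. Apply Proposition \ref{aux} (i) with the classes $\chi_p$ for $p\in R$ and with $0$ at the other places of $S$. For the resulting $\chi$, the extension $LK/K$ is ramified only above auxiliary primes. We have $\alpha_i\in\Sel(A_i,L)$ by Lemmas \ref{F} and \ref{planes}. These lemmas also show that each $d_i(v)$ is $0$ or $2$.

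The root number of $A_i$ over $K$ is $-1$, since all bad primes split. By the $\ell$-parity theorem over $\Q$ \cite[Thm.~1.4]{DD}, applied to $A_i$ and its twist by $K$, the $\ell^\infty$-Selmer corank over $K$ is odd. The quotient of $\Sha(A_i/K)\{\ell\}$ by its divisible part has even $\ell$-rank, and $A_i(K)[\ell]=0$. So $\dim\Sel_\ell(A_i/K)$ is odd, and we conclude by (\ref{par}). $\Box$

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{proof}

\begin{prop}\label{core}
Let $(\psi,\chi)$ be an odd pair. There is an odd pair $(\psi,\chi')$ such that $\Sel(A_i,L(\psi,\chi'))=\F_\ell\,\alpha_i$ for all $i$, and $\chi'-\chi$ is ramified only at auxiliary primes.
\end{prop}
{\em Proof.} Fix $i$ and write $\Sigma=\Sel(A_i,L(\psi,\chi))$. Suppose that $\dim\Sigma\geq3$. Choose an eigenvector $\beta\in\Sigma$ outside $\F_\ell\,\alpha_i$. Let $a$ be its eigenvalue and put $b=u/a$. If $b$ is an eigenvalue of $\varphi$ on $\Sigma/\F_\ell\,\alpha_i$, choose also an eigenvector $\beta'\in\Sigma$ outside $\F_\ell\,\alpha_i$ with eigenvalue $b$.

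Take $S$ as in Proposition \ref{aux}, containing all places where $\chi$ is ramified, and take all $\xi_v=0$. Part (ii) of that proposition gives $\xi$ and a prime $q$ which has type $\{a,b\}$ for $A_i$ and is silent for the other factors, such that
$$\loc_\q(\alpha_i)=0,\qquad\loc_\q(\beta)\neq0,\qquad\loc_\q(\beta')\neq0\ \text{ if $\beta'$ was chosen}.$$
The first condition is automatic if $1\notin\{a,b\}$; otherwise we include $\alpha_i$ among the $\beta_t$. Replace $\chi$ by $\chi+\xi$. The local algebras at $S$ do not change. Outside $S\cup\{q\}$ the local conditions stay unramified. So the Selmer groups of the other factors do not change. For $A_i$ the only change is that $V_{\rm nr}$ is replaced by $V'$ at $\q$.

Let $\Sigma'$ be the new Selmer group. Let $\Sigma_0=\Sigma\cap\Ker(\loc_\q)$, which contains $\alpha_i$, and let $H$ be the relaxed image at $q$. Then
$$\Sigma/\Sigma_0=H\cap V_{\rm nr},\qquad\Sigma'/\Sigma_0=H\cap V'.$$
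If $\beta'$ was chosen, then $H=V_a\oplus V_b$. So $\Sigma'=\Sigma_0$, and the dimension drops by 2. If not, the $b$-eigenspace of $\Sigma$ lies in $\F_\ell\,\alpha_i$, so $V_b\not\subset H$. By Lemma \ref{planes} we then have $H=V_a\oplus V'_b$. In this case the dimension is unchanged, and in the list of eigenvalues on $\Sigma/\F_\ell\,\alpha_i$ one occurrence of $a$ is replaced by $b^{-1}=a/u$.

The list has a second entry $a'$, which this step leaves in place. Repeat the step with $a/u$, then with $a/u^2$, and so on. Since $u$ generates $U$, the first case occurs at the latest when the moving eigenvalue reaches $u/a'$. We can therefore always lower $\dim\Sigma$ by 2 while keeping $\alpha_i$. As the dimension is odd, we arrive at $\Sigma=\F_\ell\,\alpha_i$. Now do this for each $i$ in turn. $\Box$

\medskip

\noindent{\em End of proof of Theorems \ref{t1} and \ref{t2}.} Take the odd pair given by Proposition \ref{start1} or \ref{start2} and modify it by Proposition \ref{core}. We obtain a field $L$ with $\Sel(A_i,L)=\F_\ell\,\alpha_i$ for all $i$. In Theorem \ref{t1} each $\Sha(A_i/LK)$ is finite by hypothesis. In Theorem \ref{t2} the extension $LK/K$ is still ramified only above auxiliary primes, so Proposition \ref{point} applies to each $A_i$. In both cases Proposition \ref{CT} shows that $W_L$ is a trivial torsor for an abelian variety whose $k$-points are Zariski dense. Since $W_L$ maps onto $W/S_\ell$, the $k$-points of $\Kum_{\ell-1}(Y)$ are Zariski dense. $\Box$

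\medskip

\noindent{\bf Remark} Let us check that Theorem A applies to infinitely many $Y$. Fix $K$ as in Section \ref{heegner}. By Proposition \ref{aux} there are infinitely many Kolyvagin primes $q$ for $E_1$ which are silent for $E_2$ and at which $\Sel_\ell(E_1/\Q)$ vanishes. The relaxed image at such a $q$ contains $V'_1$. This gives a class $\alpha_1\in\H^1(\Q,E_1[\ell])$ which spans $V'_1$ at $q$ and satisfies the usual Selmer conditions elsewhere. Construct $\alpha_2$ in the same way, with the curves exchanged. Then $Y(\Q_q)=\emptyset$, while $\Kum_{\ell-1}(Y)$ is everywhere locally soluble by Lemma \ref{planes} (iii).

\end{document}
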